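# Critical dynamics of the strongly confined dilute Bose gas: from 3d hard spheres to the renormalised 2d Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional bosons in a disc-shaped trap, interacting in the Gross–Pitaevskii scaling through a repulsive potential of finite range, hard spheres included. Temperature and density lie in the critical window of the two-dimensional gas, where there is no condensate wave function. We prove that the many-body dynamics converges, for all times, to the flow of the Wick-ordered two-dimensional Gross–Pitaevskii equation with random initial data. The coupling constant is given by the scattering length and the transverse ground state. The result covers multi-time correlations in equilibrium and a large class of non-equilibrium states, including sudden changes of the interaction.

## 1 Introduction

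Many experiments on Bose gases in disc-shaped traps concern the neighbourhood of the Berezinskii–Kosterlitz–Thouless transition [14]. There, many low modes are highly occupied and fluctuate, and physicists describe them by a random solution of the two-dimensional Gross–Pitaevskii equation [3, 26]. The rigorous derivations of this equation from three dimensions, by Chen and Holmer [7] and Boßmann [4], start from a complete condensate and do not reach this regime. The aim of this paper is to derive the equation in the critical regime, for a dilute gas with a realistic interaction.

We use coordinates $z=(x,y)\in X=\mathbb T^2\times\mathbb R$, where $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Let $E_0$ and $\chi>0$ be the lowest eigenvalue and the normalised ground state of $-\partial_y^2+V^\perp$. On the bosonic Fock space we consider $H=\bigoplus_N H_N$, where

$$H_N=\sum_{j=1}^N\Big(-\Delta_j+\frac{V^\perp(y_j/\varepsilon)-E_0}{\varepsilon^2}\Big)+\sum_{i<j}w_\mu(z_i-z_j),\qquad w_\mu(z)=\frac1{\mu^2}w\Big(\frac z\mu\Big),\qquad \mu=\nu\varepsilon. \tag{1}$$

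This is the Gross–Pitaevskii scaling of [4], with $1/\nu$ in place of the particle number. If lengths are measured in units of $\mu$, the potential $w$ is fixed and the trap has width $1/\nu$. With $\mathfrak a$ the scattering length of $w$, put

$$b=8\pi\mathfrak a\int_{\mathbb R}\chi^4 .$$

We take the temperature to be $1/\nu$. Fix $\kappa>0$, let $\lambda_n=n^2+\kappa$ for $n\in2\pi\mathbb Z^2$, and choose the chemical potential

$$\zeta=2b\varrho-\kappa,\qquad \varrho=\sum_n\gamma_n,\qquad \gamma_n=\frac{\nu}{e^{\nu\lambda_n}-1}.$$

With $\mathcal N$ the number operator, the Gibbs state is

$$\Gamma=Z^{-1}e^{-K},\qquad K=\nu(H-\zeta\mathcal N).$$

Here $\zeta=\frac b{2\pi}\log\frac1\nu+O(1)$, and varying $\kappa$ produces every value of the $O(1)$ term. This is the critical window of [26]. The gas has about $\varrho/\nu\gg1/\nu$ particles, while each low mode holds of order $1/\nu$.

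We show that, as $\nu\to0$, the rescaled quantum field evolves according to

$$i\partial_tu=(-\Delta_x+\kappa)u+b:\!|u|^2u\!: \tag{2}$$

on $\mathbb T^2$. In equilibrium its law is the $\Phi^4_2$ measure. The solutions are distributions, so the nonlinearity has to be Wick ordered.

For condensates, the passage from mean-field interactions to the Gross–Pitaevskii scaling was achieved by Erdős, Schlein and Yau [9] and by Pickl [25], and under strong confinement in [4]. The confined ground state was treated by Schnee and Yngvason [27].

In the critical regime, Gibbs measures with non-local interactions were derived in dimensions two and three in [11, 18]. The $\Phi^4_2$ measure was obtained by Fröhlich, Knowles, Schlein and Sohinger [12]; see also [6, 17, 19, 22]. The closest results on dynamics are [10], in one dimension, and the work of Nam, Zhu and Zhu [23] on the renormalised Hartree equation in two and three dimensions. To our knowledge, all these works on the critical regime concern weak interactions, for which the limit sees the potential or its integral. Equation (2) itself was solved for Gibbs data by Bourgain [5]; see also [8, 24].

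In our setting the equation of motion of the quantum field does not resemble (2). For bounded $w$ it contains $\int w$ rather than $8\pi\mathfrak a$, and for hard spheres it has no meaning as an operator identity. We therefore never use it. We express time derivatives through commutators with the Gibbs state, and control those by a Feynman–Kac estimate that uses only the sign and the range of $w$.

Section 2 states the result, and Section 3 reduces it to three propositions. Section 4 collects auxiliary facts. The propositions are proved in Sections 5, 6 and 7.

**Notation.** The positive constants $C,c$ may change from line to line and do not depend on $\nu$ or $\varepsilon$. We always take $\nu$ small, and set $\ell=\log(1/\nu)$. We write $A\lesssim B$ for $A\le CB$, and $A\preceq B$ for $A\le C\ell^CB$. A quantity is *negligible* if it is $O(\nu^k)$ for every $k$. Entropy and relative entropy are $S(\cdot)$ and $S(\cdot|\cdot)$. Scalar products are antilinear in the first argument. For frequencies, $|n|$ is the maximum norm, and $e_n(x)=e^{in\cdot x}$.

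## 2 Main result

A *field* is a formal series $u=\sum_n\hat u(n)e_n$. Fields carry the topology of coefficientwise convergence. Let $P_0$ be the measure under which the $\hat u(n)$ are independent centred complex Gaussians with variances $1/\lambda_n$.

**Definition 2.1.** For a finitely supported $\theta:2\pi\mathbb Z^2\to[0,1]$, put $u_\theta=\sum\theta(n)\hat u(n)e_n$, $\sigma_\theta=\sum\theta(n)^2/\lambda_n$, and

$$\mathcal C_\theta(u)=(|u_\theta|^2-2\sigma_\theta)u_\theta,\qquad V_\theta(u)=\frac b2\int\big(|u_\theta|^4-4\sigma_\theta|u_\theta|^2+2\sigma_\theta^2\big).$$

The subscript $M$ stands for $\theta=1_{|n|\le M}$. The limits as $\theta\to1$ (Lemma 4.1) are denoted by $\mathcal C(u)={:\!|u|^2u\!:}$ and $V(u)$. The $\Phi^4_2$ measure is the probability measure $dP\propto e^{-V}dP_0$.

We denote by $\Phi_t$ the $P$-preserving flow of (2), which is characterised in Proposition 3.3.

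For a trigonometric polynomial $f$ on $\mathbb T^2$, let $\chi^\varepsilon=\varepsilon^{-1/2}\chi(\cdot/\varepsilon)$ and

$$\phi(f)=\sqrt\nu\,a(f\otimes\chi^\varepsilon),\qquad\varphi(f)=\phi(f)+\phi^*(f),\qquad W(f)=e^{i\varphi(f)},\qquad F_f(u)=e^{2i\,\mathrm{Re}\langle f,u\rangle}.$$

Let $\mathcal A$ be the linear span of the functions $F_f$. Quantisation is the linear map with $\mathrm{Op}(F_f)=W(f)$.

The time evolution is $U_t=e^{-it(H-\zeta\mathcal N)}$, and $Y(t)=U_t^*YU_t$. If $w$ has a hard core, $H$ acts on the wave functions that vanish where cores overlap. We extend $U_t$ and $\Gamma$ by zero to the whole Fock space, so that $U_0$ is the projection onto that subspace.

We make the following assumptions.

- **A1** *Interaction.* The potential $w:\mathbb R^3\to[0,\infty]$ is radial, vanishes for $|z|>1$, and is not almost everywhere zero. It may equal $+\infty$ on a ball around the origin, and it is bounded elsewhere.
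- **A2** *Trap.* $V^\perp$ is continuous, and $V^\perp(y)\ge c|y|^s-C$ for some $s>0$.
- **A3** *Confinement.* $\nu^{1/\delta}\le\varepsilon\le\nu^{1/2+4\delta}$ for some $\delta\in(0,1/40]$.
- **A4** *Initial data.* The states $\Gamma^{\rm in}=\Gamma^{\rm in}_\nu$ have two properties.
  - (i) For each $\alpha>0$ there is $\alpha'>0$ such that every family of operators $0\le Y\le1$ with $\limsup\mathrm{Tr}\,\Gamma Y\le\alpha'$ satisfies $\limsup\mathrm{Tr}\,\Gamma^{\rm in}Y\le\alpha$.
  - (ii) There is a probability measure $\rho$ on fields such that $\mathrm{Tr}\,\Gamma^{\rm in}\mathrm{Op}(F)\to\int F\,d\rho$ for all $F\in\mathcal A$.

**Theorem 1.** *Assume A1–A4. Then $\rho\ll P$, and for all $F_1,\dots,F_k\in\mathcal A$,*

$$\lim_{\nu\to0}\mathrm{Tr}\Big[\Gamma^{\rm in}\,\mathrm{Op}(F_1)(t_1)\cdots\mathrm{Op}(F_k)(t_k)\Big]=\int\prod_{j=1}^kF_j(\Phi_{t_j}u)\,d\rho(u). \tag{3}$$

*If moreover $\Gamma^{\rm in}\le C\Gamma$, then for all trigonometric polynomials $f,g$,*

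$$\lim_{\nu\to0}\mathrm{Tr}\Big[\Gamma^{\rm in}\,\phi^*(f)(t)\,\phi(g)(s)\Big]=\int\overline{\langle f,\Phi_tu\rangle}\,\langle g,\Phi_su\rangle\,d\rho(u). \tag{4}$$

*Both limits are uniform for times in bounded sets. The Gibbs state $\Gamma^{\rm in}=\Gamma$ satisfies A4 with $\rho=P$.*

**Remark 2.1.**

(a) The times in (3) need not be ordered. For $s=t$, (4) describes the one-particle reduced density matrix at time $t$.

(b) Every $\rho\ll P$ occurs. By Proposition 3.1 and Lemma 4.1, $\Gamma$ is asymptotic in trace norm to $\int|u_\nu\rangle\langle u_\nu|\,dP(u)$, in the notation of Section 3.1. Hence $\int|u_\nu\rangle\langle u_\nu|\,d\rho(u)$ satisfies A4, as does any family asymptotic to it. Examples are the ideal gas with chemical potential $-\kappa$, and the Gibbs state for another potential satisfying A1. Thus the theorem describes a sudden change of the interaction.

(c) Condition A4(i) holds whenever $S(\Gamma^{\rm in}|\Gamma)$ is bounded, because $\lambda\,\mathrm{Tr}\,\Gamma^{\rm in}Y\le S(\Gamma^{\rm in}|\Gamma)+\log(1+e^\lambda\mathrm{Tr}\,\Gamma Y)$ for $\lambda>0$. No convergence of the energy is assumed.

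(d) The exponent $1/2$ in A3 is the natural one: for $\varepsilon\gtrsim\nu^{1/2}$, transverse modes are thermally excited. The lower bound allows any power of $\nu$.

(e) We treat a longitudinal torus of fixed size, without external field, and obtain no rate in (3). The theorem does not assert the existence of a phase transition, which would require the infinite-volume limit.

## 3 Proof of the main result

### 3.1 The Gibbs state

Let $|u\rangle$ be the normalised coherent state with $\phi(f)|u\rangle=\langle f,u\rangle|u\rangle$. Define $\Lambda$ by $1/\Lambda=\lceil\nu^{-1/2-\delta}\rceil$. Let $\Pi$ be the projection onto the span of the *low modes* $e_n\otimes\chi^\varepsilon$, $|n|\le1/\Lambda$. Let $Z_0$ be the partition function of the ideal gas in these modes, with energies $\lambda_n$ and inverse temperature $\nu$.

The subscript $\nu$ stands for the multiplier with $\theta(n)^2=\lambda_n\gamma_n1_{|n|\le1/\Lambda}$. It tends to $1$ pointwise, and $\varrho-\sigma_\nu$ is negligible. Let $P_{0,\nu}$ be the law of $u_\nu$ under $P_0$. We regard $V_\nu$ as a function on $\mathrm{Ran}\,\Pi$, and set

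$$dP_\nu=\mathcal Z_\nu^{-1}e^{-V_\nu}dP_{0,\nu},\qquad\Gamma_*=\int|u\rangle\langle u|\,dP_\nu(u).$$

Here $\mathcal Z_\nu\ge1$ by Jensen's inequality.

**Proposition 3.1.** *Assume A1–A3. Then*

$$\|\Gamma-\Gamma_*\|_{\rm tr}\le\nu^c,\qquad Z\ge Z_0,\qquad\mathrm{Tr}\,\Gamma e^{\nu\mathcal N}\le e^{C\ell^2}.$$

In particular, all moments of $\nu\mathcal N$ in $\Gamma$ are $\preceq1$. This proposition is the only place where the value of the scattering length enters.

### 3.2 Regularity of the Gibbs state

Let $\Omega=\Gamma^{1/2}$. The operator $\frac i\nu[\varphi(f),\cdot\,]$ differentiates along a translation of the field. The next result says that $\Omega$ has two such derivatives, at only a logarithmic cost.

**Proposition 3.2.** *Assume A1–A3. For every trigonometric polynomial $f$,*

$$\|[\varphi(f),\Omega]\|_{\rm HS}\preceq\nu,\qquad\|[\varphi(f),[\varphi(f),\Omega]]\|_{\rm HS}\preceq\nu^2.$$

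Since the rate in Proposition 3.1 beats all logarithms, interpolation will give convergence of the first derivative. As we shall see, that derivative determines the dynamics.

### 3.3 Uniqueness for the limiting equation

A *dominated solution* on a time interval is a continuous random path $u(t)$ with two properties. The law of $u(t)$ is at most $CP$, uniformly in $t$. Almost surely, each Fourier coefficient satisfies the time-integrated form of (2).

The generator of (2) acts on $\mathcal A$ by

$$\mathcal LF_f=iD_fF_f,\qquad D_f(u)=2\,\mathrm{Re}\langle if,(-\Delta+\kappa)u+b\,\mathcal C(u)\rangle.$$

**Proposition 3.3.**

*(a) Two dominated solutions on the same probability space that agree at time $0$ agree almost surely.*

*(b) There is a group of $P$-preserving maps $\Phi_t$, defined $P$-almost everywhere, such that $t\mapsto\Phi_tu$ is a dominated solution under $P$.*

*(c) Let $a_t$ be a bounded, weak-$*$ continuous family in $L^\infty(P)$ with*

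$$\frac d{dt}\int a_tG\,dP=-\int a_t\,\mathcal LG\,dP\qquad(G\in\mathcal A). \tag{5}$$

*Then $a_t=a_0\circ\Phi_t$.*

Bourgain's solutions [5] are dominated, so $\Phi_t$ is his flow. We need uniqueness without any space-time regularity, because the quantum limit supplies none. The use of a Liouville equation to identify a quantum limit follows Ammari and Nier [2].

### 3.4 Proof of Theorem 1

The Weyl relations give $\mathrm{Op}(F)\mathrm{Op}(G)=\mathrm{Op}(FG)+O(\nu)$ in norm, and

$$\|(W(f)-F_f(u))|u\rangle\|^2\le\nu\|f\|_2^2. \tag{6}$$

By Proposition 3.1 and Lemma 4.1, therefore, $\mathrm{Tr}\,\Gamma\,\mathrm{Op}(F)\to\int F\,dP$. This proves the last sentence of the theorem. Moreover, $\limsup\|\mathrm{Op}(F)\|\le\|F\|_\infty$, since $\mathrm{Op}(F)$ differs by $O(\nu)$ from the anti-Wick quantisation of $F$.

**Step 1: the commutator with $\Gamma$.** Fix $f$, and write $W=W(f)$ and $Y_s=W(sf/\nu)\,Y\,W(sf/\nu)^*$ for an operator $Y$. Proposition 3.2 shows that the first two derivatives of $s\mapsto\Omega_s$ have Hilbert–Schmidt norm $\preceq1$. Since $\Gamma_s=\Omega_s^2$, it follows that $\|\partial_s^2\Gamma_s\|_{\rm tr}\preceq1$.

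Write $dP_\nu\propto e^{-\mathcal H_\nu}du$, where $\mathcal H_\nu=\sum|\hat u(n)|^2/\gamma_n+V_\nu$. Let $D_{f,\nu}$ be the derivative of $\mathcal H_\nu$ in the direction $if$. By Lemma 4.1, $D_{f,\nu}(u_\nu)\to D_f(u)$ in $L^2(P_0)$. The second derivative in this direction is $O(\ell+\|u\|_2^2)$.

The operator $W(sf/\nu)$ maps $|u\rangle$ to a multiple of $|u+isf\rangle$. Changing variables gives

$$\partial_s(\Gamma_*)_s\big|_{s=0}=\int D_{f,\nu}(u)\,|u\rangle\langle u|\,dP_\nu,\qquad\|\partial_s^2(\Gamma_*)_s\|_{\rm tr}\preceq1.$$

For $Y=\Gamma-\Gamma_*$, Taylor's formula now yields $\|\partial_sY_s\|_{\rm tr}\preceq\nu^c/h+h$ for every $h>0$. Choose $h=\nu^{c/2}$, and apply Taylor's formula to $\Gamma_s$ at $s=\nu$. With a new $c>0$, we obtain

$$\Big\|\frac{W\Gamma W^*-\Gamma}\nu-\int D_{f,\nu}(u)\,|u\rangle\langle u|\,dP_\nu\Big\|_{\rm tr}\le\nu^c. \tag{7}$$

**Step 2: the Liouville equation.** Fix $F\in\mathcal A$, and put $A=\mathrm{Op}(F)$ and $a_t^\nu(u)=\langle u_\nu|A(t)|u_\nu\rangle$. These functions are uniformly bounded.

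Use an eigenbasis of $K$, and let $p_j>0$ be the corresponding eigenvalues of $\Gamma$. Let $L_{jk}=\int_0^1p_j^sp_k^{1-s}ds$, and consider the Duhamel two-point function

$$\Theta(t)=\sum_{j,k}L_{jk}\,A(t)_{jk}W_{kj}.$$

We have $A(t)_{jk}=(p_k/p_j)^{it/\nu}A_{jk}$ and $L_{jk}\log(p_k/p_j)=p_k-p_j$. Hence

$$\Theta'(t)=\frac i\nu\sum_{j,k}(p_k-p_j)A(t)_{jk}W_{kj}=-\frac i\nu\mathrm{Tr}\big[(W\Gamma W^*-\Gamma)\,WA(t)\big].$$

Both series converge absolutely and uniformly in $t$, by the Cauchy–Schwarz inequality. From $|L_{jk}-p_k|\le|\sqrt{p_j}-\sqrt{p_k}|(\sqrt{p_j}+\sqrt{p_k})$ we also get

$$|\Theta(t)-\mathrm{Tr}\,\Gamma WA(t)|\le2\|A\|\,\|[W,\Omega]\|_{\rm HS}\preceq\nu.$$

Insert Proposition 3.1, (6) and (7), and then pass from $P_\nu$ to $P$ by Lemma 4.1. Uniformly in $t$,

$$\Theta(t)=\mathrm{Tr}\,\Gamma WA(t)+o(1)=\int a_t^\nu F_f\,dP+o(1),\qquad\Theta'(t)=-\int a_t^\nu\,\mathcal LF_f\,dP+o(1).$$

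The span $\mathcal A$ is dense in $L^1(P)$. By the Arzelà–Ascoli theorem, every sequence $\nu\to0$ has a subsequence along which $a_t^\nu$ converges weak-$*$, locally uniformly in $t$, to a solution of (5). Its initial value is $F$, by (6) and because $\mathrm{Tr}\,\Gamma_*(1-U_0)\le\nu^c$. Proposition 3.3 identifies the limit. Thus, locally uniformly in $t$,

$$\mathrm{Tr}\,\Gamma\,\mathrm{Op}(G)A(t)\to\int G\,(F\circ\Phi_t)\,dP\qquad(G\in\mathcal A). \tag{8}$$

**Step 3: strong convergence and products.** For a bounded family of operators $Y$ and $\mathsf F\in L^\infty(P)$, write $Y\rightsquigarrow\mathsf F$ if

$$\limsup\|(Y-\mathrm{Op}(G))\Omega\|_{\rm HS}\le\|\mathsf F-G\|_{L^2(P)}\qquad\text{for all }G\in\mathcal A.$$

We have $\|A(t)\Omega\|_{\rm HS}\le\|A\Omega\|_{\rm HS}\to\|F\|_{L^2(P)}$. Expanding the square and using (8), we get $A(t_\nu)\rightsquigarrow F\circ\Phi_t$ whenever $t_\nu\to t$.

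Suppose that $Y\rightsquigarrow\mathsf F$ and $Y'\rightsquigarrow\mathsf F'$. By Proposition 3.2, $\|[\mathrm{Op}(G'),\Omega]\|_{\rm HS}\to0$ for $G'\in\mathcal A$. We may therefore replace, successively,

$$YY'\Omega\ \to\ Y\mathrm{Op}(G')\Omega\ \to\ Y\Omega\,\mathrm{Op}(G')\ \to\ \mathrm{Op}(G)\Omega\,\mathrm{Op}(G')\ \to\ \mathrm{Op}(GG')\Omega.$$

The total error is at most $C\|\mathsf F'-G'\|_{L^2(P)}+\|G'\|_\infty\|\mathsf F-G\|_{L^2(P)}+o(1)$. Choose first $G'$ and then $G$. The triangle inequality gives $YY'\rightsquigarrow\mathsf F\mathsf F'$.

**Step 4: general initial states.** Any bounded Borel function $\mathsf F$ can be approximated in $L^2(P+\rho)$ by $G\in\mathcal A$ with $\|G\|_\infty\le\sup|\mathsf F|+1$. To see this, approximate by a continuous compactly supported function of finitely many modes, periodise it, and take Fejér means.

Apply this to the indicator of a $P$-null set, and use A4 for a multiple of $\mathrm{Op}(G)^*\mathrm{Op}(G)$. This gives $\rho\ll P$.

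Now let $Y$ be the operator product in (3), and $\mathsf F$ the integrand. By Step 3, $Y\rightsquigarrow\mathsf F$. For $G$ as above, $Y-\mathrm{Op}(G)$ has norm bounded independently of $G$, and $\limsup\mathrm{Tr}\,\Gamma|Y-\mathrm{Op}(G)|^2$ is arbitrarily small. By A4(i) the same holds for $\Gamma^{\rm in}$, and A4(ii) gives (3). The limit is locally uniform, because the times were allowed to vary with $\nu$ and the right side is continuous in them.

**Step 5: the density matrix.** For $\varphi=\varphi(f)$, the inequality $\varphi^6\le\min(\varphi^6,\nu^{-c})+\nu^c\varphi^{12}$ and Proposition 3.1 give $\mathrm{Tr}\,\Gamma\varphi^6\lesssim1$. Write $2\phi(f)=\varphi(f)+i\varphi(if)$, and replace each $\varphi$ by $h^{-1}\sin(h\varphi)\in\mathrm{Op}(\mathcal A)$. By stationarity of $\Gamma$ and $\Gamma^{\rm in}\le C\Gamma$, this changes the left side of (4) by $O(h^2)$, uniformly in $\nu,s,t$. The same is true on the right, since $\rho\le CP$. So (4) follows from (3). ∎

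## 4 Preliminaries

**Lemma 4.1.** *Let $1\le p<\infty$, $M\ge2$, and $\mathcal R_M=\mathcal C-\mathcal C_M$.*

*(a) As $\theta\to1$ pointwise, $V_\theta$, $e^{-V_\theta}$ and each Fourier coefficient of $\mathcal C_\theta$ converge in $L^p(P_0)$.*

*(b) In $L^2(P_0)$, the $n$-th coefficient of $\mathcal C$ has norm $\lesssim(2+|n|)^{-1}\log(2+|n|)$. That of $\mathcal R_M$ has norm $\lesssim(M+|n|)^{-1}\log(M+|n|)$.*

*(c) If $\theta$ is supported in $|n|\le M$, then $P_0(\|u_\theta\|_\infty>s)\lesssim M^2e^{-cs^2/\log M}$.*

*Proof.* These facts are standard; see [24]. The $n$-th coefficient of $\mathcal C$ is a Wick polynomial with variance

$$2\sum_{n_1-n_2+n_3=n}(\lambda_{n_1}\lambda_{n_2}\lambda_{n_3})^{-1}.$$

For $\mathcal R_M$ the sum is restricted to $\max|n_j|>M$. Some $|n_j|$ is at least $|n|/3$, and the convolution of $1/\lambda$ with itself at $k$ is $\lesssim(2+|k|)^{-2}\log(2+|k|)$. This gives (b).

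The same sums give $L^2$ convergence of $\mathcal C_\theta$ and $V_\theta$, and $\|V_\theta-V_{\theta'}\|_{L^2}\lesssim M^{-1/2}$ for $\theta'=\theta1_{|n|\le M}$. By hypercontractivity, all $L^p$ norms of Gaussian polynomials of bounded degree are equivalent, also for polynomials with values in a Hilbert space. Since $V_{\theta'}\ge-C\log^2M$, Nelson's argument gives $P_0(V_\theta<-C\log^2M-1)\lesssim e^{-cM^{1/4}}$, uniformly in $\theta$. This proves (a).

For (c), Bernstein's inequality reduces the supremum to a maximum over $CM^2$ points. ∎

Tile $\mathbb T^2$ by square *blocks* $B$ of side $\Lambda$. Sobolev's inequality on each block shows that every trigonometric polynomial $g$ with frequencies $|n|\le1/\Lambda$ satisfies

$$\sum_B\sup_B|g|^2\lesssim\Lambda^{-2}\|g\|_2^2. \tag{9}$$

From now on we divide wave functions by $\chi^\varepsilon$ in each variable. The one-particle space becomes $L^2(X,m)$, with the probability measure $dm=\chi^\varepsilon(y)^2dx\,dy$. The one-particle operator in (1) becomes $T=-\Delta_x+T_y$, with quadratic form $\int|\nabla\psi|^2dm$. Low modes are now functions of $x$ alone.

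By A2, $\chi$ is bounded and Lipschitz, and $T_y$ has a spectral gap $c\varepsilon^{-2}$. Moreover,

$$\mathrm{Tr}\,e^{-sT}\lesssim1+s^{-1}\quad(s\ge\varepsilon^2),\qquad\|e^{-sT_y}1_I\|_2^2\lesssim|I|^2\varepsilon^{-1}(s^{-1/2}+\varepsilon^{-1})\quad(s>0) \tag{10}$$

for every interval $I$. For $s\le\varepsilon^2$, the second bound follows by comparison with the free heat kernel, since $V^\perp$ is bounded below. For larger $s$ it follows by contractivity.

We use three further published results.

- *Dyson's lemma* [21, Lemma 2.5]. If $r\ge\mu$ and $A$ is the mean of $\psi$ over the sphere $|z|=r$, then
$$\int_{|z|<r}\big(|\nabla\psi|^2+\tfrac12w_\mu|\psi|^2\big)dz\ge4\pi\mathfrak a\mu|A|^2.$$
- *The Strichartz estimate of Herr and Kwak* [15, Theorem 1.1]. On a bounded time interval $I$,
$$\|e^{it\Delta}g_M\|_{L^4(I\times\mathbb T^2)}\le C_I(\log M)^{1/4}\|g\|_2.$$
- *The superposition principle* [1, Theorem 7.1]. Let a weakly continuous curve of probability measures $\rho_t$ on $\mathbb R^\infty$ solve the continuity equation, tested against smooth cylinder functions, for a Borel vector field whose components lie in $L^1(d\rho_t\,dt)$. Then the $\rho_t$ are the marginals of a probability measure on continuous paths, concentrated on componentwise integral curves.

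## 5 Proof of Proposition 3.1

Set $R=\nu^{1/2+3\delta}$ and $\eta=\nu^{\delta/4}$. Then $\varepsilon\ll R\ll\Lambda\ll\sqrt\nu$. Let $Q(x)$ be the square of side $R$ centred at $x$.

### 5.1 Softening the interaction

We replace $w_\mu$ by a soft potential, using only the kinetic energy of high modes. This idea comes from [20, 28].

**Lemma 5.1.** *Let $z_0=(x_0,y_0)$ with $\chi_0:=\chi(y_0/\varepsilon)\ge\eta$, and let $Q=Q(x_0)$. Let $\psi=\psi_1+\psi_2$, where $\psi_1$ is smooth and independent of $y$. Then*

$$\int_{Q\times\mathbb R}\Big((1+3\eta)|\nabla\psi_2|^2+\tfrac12w_\mu(z-z_0)|\psi|^2\Big)dm\ge(1-C\eta)\frac{4\pi\mathfrak a\nu\chi_0^2}{R^2}\int_{Q\times\mathbb R}|\psi|^2dm-\frac{C\nu R^2}\eta\sup_Q|\nabla\psi_1|^2.$$

*Proof.* First let $\psi_1=0$. Put $r=\eta^2\varepsilon$ and $D=\int_{Q\times\mathbb R}|\nabla\psi|^2dm$. Let $A$ be the mean of $\psi$ over the sphere of radius $r$ around $z_0$. On the cube $\mathcal K$ of side $2r$ around $z_0$, the density of $m$ is at least $(1-C\eta)\chi_0^2/\varepsilon$. By Dyson's lemma,

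$$D+\tfrac12\int w_\mu(z-z_0)|\psi|^2dm\ge(1-C\eta)4\pi\mathfrak a\nu\chi_0^2|A|^2.$$

Let $\bar\psi(x)$ be the transverse $m$-average of $\psi$. The spectral gap gives $\int_{Q\times\mathbb R}|\psi-\bar\psi|^2dm\lesssim\varepsilon^2D$. We compare successive means.

- By the trace inequality, $A$ and the Lebesgue mean of $\psi$ over $\mathcal K$ have squared distance $\lesssim\varepsilon\eta^{-2}r^{-1}D=\eta^{-4}D$.
- The means of $\psi$ and $\bar\psi$ over $\mathcal K$ have squared distance $\lesssim\varepsilon^3\eta^{-2}r^{-3}D=\eta^{-8}D$.
- The means of $\bar\psi$ over $\mathcal K$ and over $Q$ have squared distance $\lesssim\ell^2D$. This follows from Poincaré's inequality on $O(\ell)$ concentric dyadic squares.

With Poincaré's inequality on $Q$, we obtain $R^{-2}\int_{Q\times\mathbb R}|\psi-A|^2dm\lesssim\eta^{-8}D$. Hence

$$|A|^2\ge(1-\eta)R^{-2}\int_{Q\times\mathbb R}|\psi|^2dm-C\eta^{-9}D.$$

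Since $\nu\eta^{-9}\ll\eta$, the claim follows for $\psi_1=0$, with $1+\eta$ in place of $1+3\eta$.

In general, use a cutoff to construct $\tilde\psi_1$ that equals $\psi_1$ for $|z-z_0|\le\mu$ and $\psi_1(x_0)$ for $|z-z_0|\ge2\mu$. With $s=\sup_Q|\nabla\psi_1|$, we have $\int|\nabla\tilde\psi_1|^2dm\lesssim\nu\mu^2s^2$, and $|\tilde\psi_1-\psi_1|\lesssim Rs$ on $Q\times\mathbb R$. Apply the first case to $\tilde\psi_1+\psi_2$, which equals $\psi$ on the support of the potential, and use the Cauchy–Schwarz inequality. ∎

Define $U(z,z')=R^{-2}\chi(y'/\varepsilon)^2$ if $\chi(y'/\varepsilon)\ge\eta$, the square $Q(x')$ lies in a single block, and $x\in Q(x')$. Otherwise set $U=0$.

Fix all particles but one, and split the wave function of that particle as $\psi=\Pi\psi+\Pi^\perp\psi$. In each block, average Lemma 5.1 over the fixed particles lying above it. For those that violate the first two conditions in the definition of $U$, use instead that the left side, integrated over the block, is non-negative.

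Sum over blocks. By (9), the error terms add up to at most $C\nu R^2\eta^{-1}\Lambda^{-4}\|\psi\|^2\le\eta\|\psi\|^2$. Multiply by $1-4\eta$ and sum over particles. This gives the form inequality

$$K\ge K_0'+V^\flat,\qquad K_0'=\nu\,d\Gamma\big((T+\kappa)\Pi+\eta T\Pi^\perp\big),\qquad V^\flat=\sum_BE_B-\alpha\nu\mathcal N. \tag{11}$$

Here $d\Gamma$ denotes second quantisation and $\alpha=2b\varrho+\eta$. If $n\ge2$ particles lie above $B$, then

$$E_B=\frac{a'\nu^2}{n-1}\sum_{j\ne k\text{ above }B}U(z_j,z_k),\qquad a'=(1-C\eta)4\pi\mathfrak a.$$

If $n\le1$, then $E_B=0$.

### 5.2 Upper bound on the partition function

On $\mathrm{Ran}\,\Pi^\perp$ we have $T\ge\Lambda^{-2}$. So (10) gives $\mathrm{Tr}\,\Pi^\perp e^{-\nu\eta T}\le e^{-\nu^{-\delta}}$, and $\mathrm{Tr}\,e^{-K_0'}=Z_0(1+O(\nu))$.

The Gibbs state of $K_0'$ is a mixture of coherent states with a Gaussian weight $P_0'$. Such upper-symbol representations are also used for $\Phi^4$ limits in [19]. Under $P_0'$, the field $\Pi u$ has law $P_{0,\nu}$, and $\mathbb E\|\Pi^\perp u\|^2\le e^{-\nu^{-\delta}}$. The min-max principle and the Golden–Thompson inequality yield

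$$Z\le Z_0(1+C\nu)\int\langle u|e^{-V^\flat}|u\rangle\,dP_0'(u). \tag{12}$$

In the state $|u\rangle$, the positions form a Poisson process with intensity $\nu^{-1}|u|^2dm$. Different blocks are therefore independent. Put

$$m_B=\int_{B\times\mathbb R}|u|^2dm,\qquad I_B=\iint_{(B\times\mathbb R)^2}U(z,z')|u(z)|^2|u(z')|^2\,dm\,dm,\qquad k_B=\max\Big(1,\Big\lceil\frac{m_B}{\nu\eta}\Big\rceil\Big).$$

**Lemma 5.2.** *We have $\langle u|e^{-V^\flat}|u\rangle\le e^{-\mathcal V(u)}$, where*

$$\mathcal V(u)=(1-\eta)^2a'\sum_B\frac{I_B}{k_B}-(\alpha+\eta)\|u\|^2.$$

*The same holds with $\alpha+1$ in place of $\alpha$.*

*Proof.* Consider a block with $m_B>0$, and condition on the number $n$ of points. They are then independent and identically distributed. The energy $E_B$ is at least the average, over permutations $\pi$, of

$$\sum_{i\le n/2}2a'\nu^2U(z_{\pi(2i-1)},z_{\pi(2i)}).$$

As in Hoeffding's treatment of $U$-statistics [16], Jensen's inequality gives

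$$\mathbb E[e^{-E_B}\mid n]\le(1-\omega)^{\lfloor n/2\rfloor},\qquad\omega=1-\mathbb E\,e^{-2a'\nu^2U(z_1,z_2)}\ge(1-\eta)\frac{2a'\nu^2I_B}{m_B^2}.$$

The last step uses $2a'\nu^2U\le\eta$.

The weight $e^{\alpha\nu n}$ produces the factor $\exp((e^{\alpha\nu}-1)m_B/\nu)\le e^{(\alpha+\eta)m_B}$ and increases the Poisson mean. The increase only lowers the expectation of $(1-\omega)^{\lfloor n/2\rfloor}$, so we may ignore it.

Write $n$ as a sum of $k_B$ independent Poisson variables with mean $\lambda=m_B/(\nu k_B)\le\eta$. Each summand is at least $2$ with probability at least $(1-\eta)\lambda^2/2$, and $\lfloor n/2\rfloor$ is at least the number of such summands. Hence

$$\mathbb E(1-\omega)^{\lfloor n/2\rfloor}\le\exp\big(-\tfrac12(1-\eta)k_B\omega\lambda^2\big)\le\exp\big(-(1-\eta)^2a'I_B/k_B\big).\qquad∎$$

*A bound for all fields.* Fix $c_0>0$ with $c_0<\max\chi$. Let $\tilde m_B$ be the part of $m_B$ coming from points with $Q(x)\subset B$ and $\chi(y/\varepsilon)\ge c_0$. Partition the relevant part of $B$ into $O(\Lambda^2/R^2)$ squares of side at most $R/2$. The Cauchy–Schwarz inequality gives $I_B\ge c\tilde m_B^2/\Lambda^2$.

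By (9), the boundary layers of the blocks carry at most a fraction $CR/\Lambda$ of $\|\Pi u\|^2$. So, for a small $c_1>0$, the condition $\|\Pi^\perp u\|\le c_1\|u\|$ implies $\sum\tilde m_B\ge c\|u\|^2$. Since $\sum\Lambda^2k_B\le1+\eta\|u\|^2$, it then follows that

$$\sum_B\frac{I_B}{k_B}\ge\frac{c\|u\|^4}{1+\eta\|u\|^2}.$$

If the condition fails, we drop this sum. As $\alpha\lesssim\ell\ll1/\eta$, in either case

$$\mathcal V(u)\ge-C\ell^2-C\ell\|\Pi^\perp u\|^2. \tag{13}$$

The Gaussian expectation of $\exp(2C\ell\|\Pi^\perp u\|^2)$ is at most $2$. Applying (12) and (13) with $\alpha+1$, we obtain

$$\mathrm{Tr}\,e^{-K+\nu\mathcal N}\le Z_0e^{C\ell^2}. \tag{14}$$

*A sharp bound for typical fields.* Let $\mathcal G$ be the event that $\|\Pi u\|_\infty\le\eta^{-1/8}$ and $\|\Pi^\perp u\|\le\nu^5$. Lemma 4.1(c) and Markov's inequality give $P_0'(\mathcal G^c)\le e^{-\nu^{-c}}$. By (13) and the Cauchy–Schwarz inequality, $\mathcal G^c$ contributes negligibly to the integral in (12).

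On $\mathcal G$, every $k_B$ equals $1$. Replacing $u$ by $\Pi u$ in $\sum I_B$ costs $O(\nu)$. Bernstein's inequality $\|\nabla\Pi u\|_\infty\lesssim\Lambda^{-1}\|\Pi u\|_\infty$ then gives

$$\sum_BI_B\ge\int\chi^4\int|\Pi u|^4-C(\eta^2+R/\Lambda)\eta^{-1/2}-C\nu.$$

Since $4\pi\mathfrak a\int\chi^4=b/2$, we find $\mathcal V(u)\ge V_\nu(\Pi u)-b\varrho^2-C\eta^{1/2}$ on $\mathcal G$. Therefore

$$\log Z\le\log(Z_0\mathcal Z_\nu)+b\varrho^2+\nu^c. \tag{15}$$

### 5.3 A trial state

Let $j$ solve $(-2\Delta+w_\mu)j=0$ with $j\to1$ at infinity. It is non-negative and radially increasing, and $j\ge1-\mathfrak a\mu/|z|$, with equality for $|z|\ge\mu$ [21, Appendix C]. Put $r_1=\mu\nu^{-\delta}$ and $f=\min(1,j/j(r_1))$. Then

$$\int(2|\nabla f|^2+w_\mu f^2)\,dz=\frac{8\pi\mathfrak a\mu}{1-\mathfrak a\nu^\delta},\qquad\int(1-f^2)\,dz\lesssim\mu r_1^2.$$

Let $J$ be multiplication by $\min_{i<j}f(z_i-z_j)$, with $J=1$ for $N\le1$. Almost everywhere,

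$$|\nabla J|^2+J^2\sum_{i<j}w_\mu(z_i-z_j)\le\sum_{i<j}(2|\nabla f|^2+w_\mu f^2)(z_i-z_j),\qquad1-J^2\le\sum_{i<j}(1-f^2)(z_i-z_j).$$

For even $g\ge0$ and $u\in\mathrm{Ran}\,\Pi$, Young's inequality gives

$$\Big\langle u\Big|\sum_{i<j}g(z_i-z_j)\Big|u\Big\rangle\le\frac{\|g\|_{L^1}}{2\nu^2\varepsilon}\int\chi^4\int|u|^4. \tag{16}$$

Also $\int\|u\|_4^4\,dP_\nu\lesssim\ell^2$, by Lemma 4.1. Thus, by A3,

$$p:=\mathrm{Tr}\,\Gamma_*(1-J^2)\preceq\nu^{1-2\delta}\varepsilon^2\le\nu^{2+6\delta}.$$

The state $\tilde\Gamma=J\Gamma_*J/(1-p)$ satisfies $\|\tilde\Gamma-\Gamma_*\|_{\rm tr}\lesssim\sqrt p$.

*Energy.* Put $K_1=\nu\,d\Gamma(T-\zeta)$. Integration by parts gives

$$\langle J\Psi,KJ\Psi\rangle=\nu\int\Big(|\nabla J|^2+J^2\sum w_\mu\Big)|\Psi|^2+\mathrm{Re}\langle J^2\Psi,K_1\Psi\rangle.$$

On the low modes $|K_1|\lesssim\nu\Lambda^{-2}\mathcal N$. Removing $J^2$ from the last term in the state $\Gamma_*$ therefore costs at most $\sqrt p\,\|K_1\Gamma_*^{1/2}\|_{\rm HS}\preceq\sqrt p\,\Lambda^{-2}\preceq\nu^\delta$. With (16),

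$$(1-p)\mathrm{Tr}\,\tilde\Gamma K\le\mathrm{Tr}\,\Gamma_*K_1+\frac b2\int\|u\|_4^4\,dP_\nu+\nu^c.$$

*Entropy.* Write $\Gamma_*=(1-p)\sigma_1+p\sigma_2$, with $(1-p)\sigma_1=\Gamma_*^{1/2}J^2\Gamma_*^{1/2}$. The states $\sigma_1$ and $\tilde\Gamma$ have the same non-zero eigenvalues. The state $\sigma_2$ lives on $O(\Lambda^{-2})$ modes, so the Gibbs variational principle for $\nu^2\mathcal N$ gives $S(\sigma_2)\le\nu^2\mathrm{Tr}\,\sigma_2\mathcal N+C\Lambda^{-2}\ell$. As $p\sigma_2\le\Gamma_*$, we get $pS(\sigma_2)\preceq\nu$. The entropy of a mixture exceeds the mean entropy by at most the entropy of the weights. Hence

$$S(\Gamma_*)\le(1-p)S(\tilde\Gamma)+\nu^c.$$

*Conclusion.* The ideal Gibbs state of the low modes is $\Gamma_0=\int|u\rangle\langle u|\,dP_{0,\nu}$. By monotonicity of the relative entropy,

$$S(\Gamma_*|\Gamma_0)\le S(P_\nu|P_{0,\nu})=-\int V_\nu\,dP_\nu-\log\mathcal Z_\nu.$$

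Combining the last three displays, we obtain

$$(1-p)\big(\mathrm{Tr}\,\tilde\Gamma K-S(\tilde\Gamma)\big)\le-\log(Z_0\mathcal Z_\nu)-b\varrho^2+\nu^c.$$

The right side is negative, so the factor $1-p$ can be dropped. The Gibbs variational principle gives $Z\ge Z_0$, and (14) then gives the exponential bound. Finally, by (15),

$$S(\tilde\Gamma|\Gamma)=\mathrm{Tr}\,\tilde\Gamma K-S(\tilde\Gamma)+\log Z\le2\nu^c.$$

Pinsker's inequality completes the proof. ∎

## 6 Proof of Proposition 3.2

### 6.1 Reduction to creation operators

Conjugation by Weyl operators is a unitary representation of an abelian group on the Hilbert–Schmidt operators, because the phases cancel. Its generators $\mathrm{ad}\,\varphi(g)=[\varphi(g),\cdot\,]$ are therefore commuting self-adjoint operators. In their joint spectral representation,

$$|\mathrm{ad}\,\varphi(f)|\le2\sum_n|\hat f(n)|\,|\mathrm{ad}\,\phi^*(e_n)|.$$

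The operator $\Omega$ lies in all the relevant domains, since it commutes with $\mathcal N$ and all moments of $\mathcal N$ are finite. So it suffices to prove both bounds with $\phi^*=\phi^*(e_n)$ in place of $\varphi(f)$.

Put $t=\nu/2$ and $\vartheta=e^{t(\zeta-n^2)}=1+O(\nu\ell)$, and define $\mathcal DY=Y\phi^*-\vartheta\phi^*Y$. Then

$$\begin{aligned}[\Omega,\phi^*]&=\mathcal D\Omega+(\vartheta-1)\phi^*\Omega,\\ [[\Omega,\phi^*],\phi^*]&=\mathcal D^2\Omega+2(\vartheta-1)\phi^*\mathcal D\Omega+(\vartheta-1)^2(\phi^*)^2\Omega.\end{aligned}\tag{17}$$

### 6.2 Marked paths

We use the Feynman–Kac formula and the monotonicity of its weights for repulsive potentials, in the spirit of Ginibre [13]. Let $\mathbf E_z$ be the expectation for the diffusion with generator $-T$, started at $z$. Its invariant measure is $m$. For two paths on $[0,t]$, put

$$\xi(\omega,\omega')=1-\exp\Big(-\int_0^tw_\mu(\omega(s)-\omega'(s))\,ds\Big),$$

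with $\xi=1$ if their hard cores meet. For a non-negative symmetric function $Y$ of $N$ paths $\boldsymbol\omega$, define the operator

$$(B_Y\Psi)(z_1,\dots,z_N)=\mathbf E_{z_1,\dots,z_N}\Big[Y(\boldsymbol\omega)\prod_{i<j}(1-\xi(\omega_i,\omega_j))\,\Psi(\boldsymbol\omega(t))\Big]$$

on symmetric functions. Thus $B_1=e^{-tH_N}$. The formula

$$\mathbf Q[Y]=Z^{-1}\sum_Ne^{\nu\zeta N}\,\mathrm{Tr}(B_YB_1)$$

defines a probability measure on path configurations. At each time, its marginal is the position distribution of $\Gamma$. The Cauchy–Schwarz inequality for the kernels gives

$$\|B_Y\|_{\rm HS}^2\le\mathrm{Tr}(B_{Y^2}B_1). \tag{18}$$

For an additional *marked* path $\omega$, put $\pi(\omega)=\prod_j(1-\xi(\omega,\omega_j))$. Define

$$q(z;\boldsymbol\omega)=\mathbf E_z[1-\pi(\omega)],\qquad k(z,z')=\mathbf E_{z,z'}[\xi(\omega,\omega')].$$

We write $\|q\|$ for the $L^2(m)$ norm in $z$.

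On $N$ particles, $a^*(e_n)\Psi=\sqrt{N+1}\,\mathcal S(e_n\otimes\Psi)$, where the symmetriser $\mathcal S$ commutes with the semigroup. In $\Omega\phi^*$, the added particle follows a marked path with weight $e_n(\omega(t))\pi(\omega)$. In $\vartheta\phi^*\Omega$ its weight is $e_n(\omega(t))$, and the prefactor is the same, because $e^{-tT}e_n=e^{-tn^2}e_n$. So $\mathcal D\Omega$ carries the factor $\pi(\omega)-1$.

In the same way, $\mathcal D^2\Omega$ has two marked paths and carries the factor

$$\pi(\omega)\pi(\omega')(1-\xi(\omega,\omega'))-\pi(\omega)-\pi(\omega')+1.$$

Its modulus is at most $(1-\pi(\omega))(1-\pi(\omega'))+\xi(\omega,\omega')$.

Integrate out the marked paths, using $|e_n|=1$ and $e^{t\zeta}\lesssim1$. Hilbert–Schmidt norms are monotone under pointwise bounds on kernels. Hence (18) gives

$$\begin{aligned}\|\mathcal D\Omega\|_{\rm HS}^2+\|\phi^*\mathcal D\Omega\|_{\rm HS}^2&\lesssim\mathbf Q\big[(1+\nu N)^2\|q\|^2\big],\\ \|\mathcal D^2\Omega\|_{\rm HS}^2&\lesssim\mathbf Q\big[(1+\nu N)^2\|q\|^4\big]+\nu^2\|A_k^*\Omega\|_{\rm HS}^2,\end{aligned}\tag{19}$$

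where $A_k^*=\iint k(z,z')\,a^*(z)a^*(z')\,dm\,dm$.

### 6.3 The collision probability

Divide $[0,t]$ into equal intervals of length comparable to $\mu^2$, with right endpoints $s_l$, $l\ge1$. Put $r=\mu\ell^3$. Call a path *regular* if its oscillation on each interval is at most $r$. Tile $\mathbb T^2$ by squares of side comparable to $\sqrt\nu$. Let $n_*$ be the largest number of particles above one such square at one of the times $s_l$.

**Lemma 6.1.** *Outside an event of negligible $\mathbf Q$-probability, $\nu N\le\ell^3$, $n_*\le\ell^6$, and all paths are regular. A single path started from $m$ is also regular, up to negligible probability.*

*Proof.* The bound on $N$ follows from Proposition 3.1. Let $\mathbf Q_0$ be the measure analogous to $\mathbf Q$ for the ideal gas with one-particle operator $T+\kappa$. Its partition function is at most $2Z_0\le2Z$. Dropping the interaction therefore gives $\mathbf Q\le e^{C\ell^4}\mathbf Q_0$ on $\{\nu N\le\ell^3\}$. By A3, the numbers of squares and intervals are bounded by a power of $1/\nu$.

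Under $\mathbf Q_0$, the mean number of particles above a square is $O(\ell)$. By Wick's theorem, its $j$-th factorial moment is at most $j!(C\ell)^j$. So it exceeds $\ell^6$ with probability $\lesssim e^{-c\ell^5}$.

Let $\mathsf k$ be the one-particle propagator over one interval, restricted to paths with oscillation above $r$. Return to the representation on $L^2(dz)$. The Feynman–Kac weight of the trap is at most $e^{C\mu^2/\varepsilon^2}\lesssim1$. So $\mathsf k$ is dominated by a convolution whose kernel has mass $\lesssim e^{-c\ell^6}$, and $\|\mathsf k\|\lesssim e^{-c\ell^6}$. This proves the last assertion.

By the cycle expansion of the ideal gas and (10), the $\mathbf Q_0$-expected number of paths that are irregular on a given interval is at most

$$\sum_{j\ge1}e^{-j\nu\kappa}\,\|\mathsf k\|\,\mathrm{Tr}\,e^{-j\nu T/2}\preceq\nu^{-1}e^{-c\ell^6}.$$

A union bound completes the proof. ∎

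Suppose that all paths in $\boldsymbol\omega$ are regular. A regular marked path with $\pi(\omega)\ne1$ is within distance $3r$ of some $\omega_j$ at some time $s_l$. Hence, up to a function with negligible $L^2(m)$ norm,

$$q\le\sum_le^{-s_lT}\rho_l,\qquad\rho_l(z)=\sum_j1\big(|z-\omega_j(s_l)|\le3r\big).$$

Enclose each ball in a cube. For $s\le\nu$, the heat kernel in $x$ at time $2s$ is $\lesssim s^{-1}e^{-c|x-x'|^2/\nu}$. In the $y$-direction we use (10) and the Cauchy–Schwarz inequality. Summing over pairs of cubes gives

$$\|e^{-sT}\rho_l\|^2\lesssim Nn_*\,r^6s^{-1}\varepsilon^{-1}(s^{-1/2}+\varepsilon^{-1}).$$

Since $\varepsilon\le\sqrt\nu$,

$$\sum_ls_l^{-1/2}(s_l^{-1/4}+\varepsilon^{-1/2})\lesssim\mu^{-2}\nu^{1/2}\varepsilon^{-1/2}.$$

Using $\mu/\varepsilon=\nu$, we conclude that, up to a negligible term,

$$\|q\|\preceq\nu\sqrt{\nu Nn_*}. \tag{20}$$

Thus $\|q\|\preceq\nu$ on the good event of Lemma 6.1, while $\|q\|\le1$ always. The two $\mathbf Q$-expectations in (19) are therefore $\preceq\nu^2$ and $\preceq\nu^4$, respectively.

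### 6.4 The pair term

Apply (20) to a single path, so that $N=n_*=1$. Jensen's inequality gives $\|k\|_{\rm HS}^2\preceq\nu^3$.

Up to a kernel with negligible Hilbert–Schmidt norm, $k$ is bounded by the sum over $l$ of the probabilities that $|\omega(s_l)-\omega'(s_l)|\le3r$. By invariance of $m$, the integral of this sum in one variable is $\lesssim\nu\mu^{-2}r^3/\varepsilon$. Schur's test gives $\|k\|_{\rm op}\preceq\nu^2$.

Diagonalise the real symmetric kernel $k$, so that $A_k=\sum_i\beta_ia_i^2$. In the occupation number basis, with unit vectors $\mathbf 1_i$, the Cauchy–Schwarz inequality gives

$$|(A_k\Psi)(\mathbf n)|^2\le\sum_i\beta_i^2(n_i+1)\cdot\sum_i(n_i+2)|\Psi(\mathbf n+2\cdot\mathbf 1_i)|^2.$$

Hence $A_k^*A_k\le\|k\|_{\rm op}^2\mathcal N^2+\|k\|_{\rm HS}^2\mathcal N$. Also $[A_k,A_k^*]=\sum_i\beta_i^2(4a_i^*a_i+2)$. It follows that

$$\nu^2\|A_k^*\Omega\|_{\rm HS}^2\lesssim\big(\|k\|_{\rm op}^2+\nu\|k\|_{\rm HS}^2\big)\,\mathrm{Tr}\,\Gamma(1+\nu\mathcal N)^2\preceq\nu^4.$$

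Together with (17) and (19), this proves the proposition. ∎

## 7 Proof of Proposition 3.3

Let $u$ and $\tilde u$ be dominated solutions on $[0,t_*]$ with $u(0)=\tilde u(0)$. Negative times are treated in the same way. Write $h=-\Delta+\kappa$. In this section constants may depend on $t_*$, and $\preceq$ hides powers of $\log M$.

Since $dP/dP_0\in L^2(P_0)$, every function $Y$ satisfies

$$\|Y(u(t))\|_{L^p(\mathbb P)}\lesssim\|Y\|_{L^{2p}(P_0)}, \tag{21}$$

where $\mathbb P$ is the underlying probability. We use (21) and hypercontractivity without further comment.

### 7.1 The renormalised mass

The functions $\mathfrak m_M=\|u_M\|_2^2-\sigma_M$ converge to a limit $\mathfrak m$, with $\|\mathfrak m-\mathfrak m_M\|_{L^2(P_0)}\lesssim M^{-1}$. Along a solution,

$$\frac d{dt}\mathfrak m_M=2b\,\mathrm{Im}\langle u_M,\mathcal R_M(u)\rangle.$$

By Wick's product formula, $\langle u_M,\mathcal R_M\rangle$ is the sum of the real term $2\sigma_M(\mathfrak m-\mathfrak m_M)$ and a fourth-order Wick polynomial. By Lemma 4.1(b), the latter has variance $\preceq M^{-2}$. So $\mathfrak m(u(t))=\mathfrak m(u(0))$ almost surely, for each $t$.

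Choose versions of $\mathcal C$ and $\mathfrak m$ that are covariant and invariant, respectively, under constant phases. Then $v(t)=e^{2ib\mathfrak mt}u(t)$ solves

$$i\partial_tv=hv+b\,\mathcal C^\circ(v),\qquad\mathcal C^\circ(v)=\mathcal C(v)-2\mathfrak m(v)v.$$

The map $u\mapsto e^{2ib\mathfrak m(u)t}u$ preserves $P$, so (21) holds for $v$ as well.

### 7.2 Smoothing

**Lemma 7.1.** $\sup_{t\le t_*}\mathbb E\|u(t)-\tilde u(t)\|_{H^{1/4}}^2<\infty$.

*Proof.* Let $\Delta_M$ project onto $M/2<|n|\le M$. Both solutions have the same initial value and the same $\mathfrak m$. It therefore suffices to show that, in $L^2(\mathbb P;L^2_x)$,

$$\Big\|\Delta_M\int_0^te^{ish}\mathcal C^\circ(v(s))\,ds\Big\|\preceq M^{-1/3}. \tag{22}$$

Put $M'=M^2$ and $\tau=M^{-1/3}$. By Lemma 4.1(b), we may replace $\mathcal C^\circ$ by

$$\mathcal C^\circ_{M'}(v)=\big(|v_{M'}|^2-2\|v_{M'}\|_2^2\big)v_{M'}$$

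with an error $\preceq M^{-1}$. Cut $[0,t]$ into intervals of length $\tau$. A final shorter interval contributes $\preceq\tau$.

On $[s_0,s_0+\tau]$, compare $v(s)$ with $v^0(s)=e^{-i(s-s_0)h}v(s_0)$. Duhamel's formula and Lemma 4.1(b) give $\|(v-v^0)_{M'}\|_2\preceq\tau$ in every $L^p(\mathbb P)$. The linear flow preserves $P_0$, so Lemma 4.1(c) bounds the supremum norms of $v_{M'}$ and $v^0_{M'}$ by $\preceq1$ in every $L^p(\mathbb P)$. Replacing $v$ by $v^0$ on all intervals thus costs $\preceq\tau$.

It remains to estimate, under $P_0$,

$$\frac1\tau\,\Delta_M\int_0^\tau e^{ish}\mathcal C_{M'}^\circ(e^{-ish}u)\,ds.$$

Its $n$-th coefficient is

$$\sum_{\substack{n_1-n_2+n_3=n\\n_2\ne n_1,n_3;\ |n_j|\le M'}}\Big(\frac1\tau\int_0^\tau e^{is\Xi}ds\Big)\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3)-|\hat u(n)|^2\hat u(n),$$

where $\Xi=n^2+n_2^2-n_1^2-n_3^2=2(n_1-n_2)\cdot(n_3-n_2)$. The monomials in the sum are orthogonal, up to exchanging $n_1$ and $n_3$. So the squared norm is

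$$\lesssim M^{-4}+\sum\frac{\min(1,(\tau\Xi)^{-2})}{\lambda_{n_1}\lambda_{n_2}\lambda_{n_3}},$$

where the sum now also runs over $M/2<|n|\le M$.

If $|n_1|,|n_3|<M/16$, then $\Xi\ge M^2/5$, and these terms contribute $\preceq(\tau M^2)^{-2}$.

Otherwise, by symmetry, let $|n_1|\ge M/16$, and fix $n_2\ne n_3$. One coordinate of $n_3-n_2$ is non-zero, say the first. As the first coordinate of $n_1$ varies, $\Xi$ runs through an arithmetic progression with step at least $1$. The minima therefore sum to $O(1/\tau)$. If $k$ denotes the second coordinate of $n_1$, then $\lambda_{n_1}^{-1}\lesssim(M^2+k^2)^{-1}$, which sums to $O(1/M)$. The sums over $n_2$ and $n_3$ are logarithmic.

The squared norm is thus $\preceq(\tau M)^{-1}=M^{-2/3}$, and (22) follows. ∎

### 7.3 Pathwise uniqueness

We use an argument of Yudovich type [29]. The supremum of $|u_M|^2$ is of order $\log^2M$, which is too large for it. The Strichartz estimate lets us replace this by $\log M\log\log M$.

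Put $d=u-\tilde u$. Let $M=M_j=2^k$ with $k=2^j$, and let $M'=M^2$. Define

$$y_M=\|d_M\|_2^2,\qquad g=|u_M|^2+|\tilde u_M|^2,\qquad\beta=\|u_{M'}\|_\infty^2+\|\tilde u_{M'}\|_\infty^2+\sigma_{M'},\qquad A=C_0k\log k.$$

Under $P_0$, the value $u_M(x)$ is Gaussian with variance $O(k)$. Hence $\mathbb E\|(g-A)_+\|_{L^2_{t,x}}^2\lesssim k^2e^{-cA/k}\le k^{-21}$, if $C_0$ is large. Lemma 4.1(c) gives $\mathbb E\|\beta\|_{L^2_t}^2\lesssim k^4$.

Now use Lemmas 4.1(b) and 7.1, Markov's inequality and the Borel–Cantelli lemma. Almost surely, for all large $j$,

$$\|(g-A)_+\|_{L^2_{t,x}}\le k^{-10},\qquad\|\beta\|_{L^2_t}\le k^3,$$

and, for $u^\sharp=u$ and $u^\sharp=\tilde u$,

$$\int_0^{t_*}\Big(\|d-d_M\|_2^2+\|(\mathcal R_{M'}(u^\sharp))_M\|_2^2+\|d\|_{H^{1/4}}\|\mathcal R_M(u^\sharp)\|_{H^{-1/4}}\Big)dt\le M^{-1/5}.$$

Fix such a realisation and an interval $I=[t_0,t_1]\subset[0,t_*]$. Write $\mathcal C=\mathcal C_M+\mathcal R_M$ in the equation for $d_M$. The term containing $\sigma_M$ is real and drops out of $y_M'$. Thus

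$$\sup_Iy_M\le y_M(t_0)+C\int_I\!\int g|d_M|^2+CM^{-1/5}. \tag{23}$$

Next write $\mathcal C=\mathcal C_{M'}+\mathcal R_{M'}$. We have $\|\mathcal C_{M'}(u)-\mathcal C_{M'}(\tilde u)\|_2\lesssim\beta\|d\|_2$. So the source term in the equation for $d_M$ has $L^1(I;L^2)$ norm $\lesssim k^3(\sup_Iy_M^{1/2}+M^{-1/10})$. The Herr–Kwak estimate and Duhamel's formula give

$$\|d_M\|_{L^4(I\times\mathbb T^2)}^2\lesssim k^7\big(\sup_Iy_M+M^{-1/5}\big).$$

Splitting $g\le A+(g-A)_+$, we obtain

$$\int_I\!\int g|d_M|^2\le A\int_Iy_M+Ck^{-3}\big(\sup_Iy_M+M^{-1/5}\big).$$

For large $j$, the supremum can be absorbed into the left side of (23). Grönwall's inequality gives

$$y_M(t)\le C\big(y_M(t_0)+M^{-1/5}\big)e^{CA(t-t_0)}.$$

Now $A\lesssim j\log M_j$ and $M_{j-1}=M_j^{1/2}$. So there is $c>0$ such that, for all large $j$,

$$y_{M_j}(t_0)\le M_j^{-1/5}\quad\Longrightarrow\quad y_{M_{j-1}}(t)\le y_{M_j}(t)\le M_{j-1}^{-1/5}\qquad\text{for }0\le t-t_0\le c/j.$$

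Fix a large $j_0$. Start at time $0$ from an index $j_1$ with $\sum_{j_0<j\le j_1}c/j\ge t_*$, and lower the index by one at each step. A divergent harmonic sum is used similarly in [15]. We obtain $y_{M_{j_0}}\le M_{j_0}^{-1/5}$ on all of $[0,t_*]$. Letting $j_0\to\infty$ gives $d=0$, which proves (a).

### 7.4 The flow and the Liouville equation

Integration by parts gives $\int D_{f,\nu}F_f\,dP_\nu=0$, because $F_f$ is constant in the direction $if$. In the limit, $\int\mathcal LG\,dP=0$ for all $G\in\mathcal A$. Identities of this kind extend from $\mathcal A$ to smooth cylinder functions by Fourier inversion and cutoff. So the constant curve $P$ solves the continuity equation of (2).

The superposition principle provides a dominated solution on $[-t_*,t_*]$ with all marginals equal to $P$. Take two copies that are conditionally independent given $u(0)$. They coincide by (a), so $u(t)=\Phi_tu(0)$ for a measurable map $\Phi_t$ preserving $P$. By (a) again, every dominated solution has this form. In particular, the maps are consistent in $t_*$ and form a group. This proves (b).

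For (c), we may assume that $a_t$ is real. For a large constant $C$, the measures $(C+a_{-t})P$ are positive, have constant mass, and solve the continuity equation. After normalisation, the superposition principle represents them as the marginals of a dominated solution. Hence they are the images of $(C+a_0)P$ under $\Phi_t$. Since $\Phi_t$ preserves $P$, this says that $a_{-t}=a_0\circ\Phi_{-t}$. ∎
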